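\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\by}{\mathbf y}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}
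\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\dt}{\partial_t}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Ergodicity for the Hamiltonian $P(\Phi)_2$-model]{Ergodicity for the Hamiltonian $P(\Phi)_2$-model\\ with a space cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation $u_{tt}+(m^2-\Delta)u+g(x)\wick{p(u)}=0$ on $\R^2$, with no noise and no damping. Here $p$ is any defocusing polynomial of degree at least three, and $g\ge0$ is any non-zero smooth coupling of compact support. We prove that the flow is ergodic and weakly mixing for its Gibbs measure, the space cut-off $P(\Phi)_2$ measure. For $m=0$ we prove the Kolmogorov property, and hence mixing of all orders. No smallness is assumed. For $m>0$ the corresponding linear statement is false, because of bound states.

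The proof uses the high frequency thermal fluctuations of the field as probes. By correlating incoming and outgoing waves, we show that the light ray transform of a weak derivative of any conserved quantity vanishes. Inverting this transform leads to invariance under Cameron--Martin shifts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The object of this paper is the $P(\Phi)_2$ measure on the plane with a space cut-off, completed by a white noise velocity. Formally, it is
\begin{equation}\label{rho}
d\rho(u,v)=\frac1Z\exp\Big(-\int_{\R^2}g\wick{P(u)}-\frac12\int_{\R^2}\big(|\nabla u|^2+m^2u^2+v^2\big)\Big)du\,dv .
\end{equation}
Throughout, $m\ge0$, the function $g\in C_c^\infty(\R^2)$ is nonnegative and not identically zero, and $P$ is a polynomial of even degree $n+1\ge4$ with positive leading coefficient. We write $p=P'$.

Stochastic quantisation \cite{PW} aims at recovering such measures from the long time behaviour of an evolution equation. In its canonical version \cite{RSS}, this is a damped wave equation forced by space-time white noise. On the torus, the global dynamics was built in \cite{GKOT}, and Tolomeo \cite{Tol} proved that the $P(\Phi)_2$ measure is ergodic for it. For the quartic model, Barashkov, Di Ges\`u and Laarne \cite{BDL} recently obtained exponential convergence in $L^2$. In these works every mode of the field is attached to a thermostat. The ergodic hypothesis of statistical mechanics predicts that no thermostat is needed, so that $\rho$ should be recovered from a single trajectory of the Hamiltonian equation
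\begin{equation}\label{NLW}\tag{NLW}
\Box_mu+g\wick{p(u)}=0,\qquad \Box_m:=\dt^2-\Delta+m^2 .
\end{equation}

Invariance of Gibbs measures for nonlinear wave equations is known in many settings; see for instance \cite{MV,dS} on the line, \cite{OT} on $\mathbb T^2$, and \cite{BL} on the plane. Much less is known about ergodicity. McKean and Vaninsky conjectured it for nonlinear waves on the line, and McKean \cite{McK} proved it for the integrable sinh-Gordon equation. There is a theory for linear hyperbolic equations \cite{DK}. Jak\v si\'c and Pillet \cite{JP} proved mixing for a system with finitely many degrees of freedom coupled to a linear wave field. Our main result is the following.

\begin{theorem}\label{main}
Let $\Phi_t$ be the flow of \eqref{NLW}, which is defined $\rho$-almost everywhere and preserves $\rho$.
\begin{enumerate}
\item[(i)] For every $m\ge0$, the flow is weakly mixing, and in particular ergodic, with respect to $\rho$.
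\item[(ii)] If $m=0$, then $\Phi_t$ is a Kolmogorov automorphism for every $t\ne0$. In particular, the flow is mixing of all orders.
\end{enumerate}
\end{theorem}

The measure $\rho$ is equivalent to an explicit Gaussian measure $\rho_0$. Hence, for every $G\in L^1(\rho)$ and almost every Gaussian initial datum $\bu_0$,
\[
\lim_{T\to\infty}\frac1T\int_0^TG(\Phi_t\bu_0)\,dt=\int G\,d\rho .
\]
We also obtain return to equilibrium. If $\nu\ll\rho$ is a probability measure and $G$ is bounded, then $\int G\circ\Phi_t\,d\nu\to\int G\,d\rho$ along a set of times of density one, and along all times if $m=0$. To our knowledge, this is the first ergodicity theorem for the Gibbs measure of a renormalised wave equation with a local nonlinearity and without stochastic forcing.

\subsection{The mass gap and the failure of the heat bath picture}
The proof in \cite{Tol} has two parts. An asymptotic coupling, built by shifting the noise, shows that invariant sets are insensitive to regular perturbations of the initial data. A zero-one law then shows that they are trivial. We keep this outline, but there is now no noise to shift.

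It is natural to regard the field outside $\supp g$ as a heat bath, as in \cite{JP}. There are three obstacles.

First, for $m>0$ the bath has no time frequencies in $(-m,m)$. Its future is therefore determined by its past, and it does not produce a Markov process. This obstruction is real. If $P(x)=-\lambda x^2/2$ with $\lambda>0$ small, the operator $m^2-\Delta-\lambda g$ has an eigenvalue in $(0,m^2)$, and the energy of that mode is a non-trivial conserved quantity. By Theorem \ref{main}, an arbitrarily small quartic term destroys it, together with every other measurable conserved quantity. This is a positive temperature, non-perturbative counterpart of the radiation damping found by Soffer and Weinstein \cite{SW} for small solutions.

Second, the nonlinear part of the system has infinitely many degrees of freedom and is singular, and the bath touches only its boundary.

Third, a conserved quantity is merely measurable, and the available bounds on the linearised flow are not integrable with respect to $\rho$ when $P$ has high degree. We can therefore differentiate neither the conserved quantity nor the flow under an expectation.

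\subsection{Probing with thermal waves}
Let $F$ be a bounded conserved quantity. The contributions of concentric shells to its variance are summable, so there are shells of radius $R\to\infty$ and fixed width whose contribution is $o(1/R)$. This observation is in the spirit of Holley and Stroock \cite{HS}. A wave packet of frequency $M$ stays within a bounded distance of the light cone for a time $R\sim M^2$. Thus $F$ has correlation $o(1/M)$ with any normalised perturbation of such packets, whether incoming or outgoing.

About $M^2$ packets of this frequency cross $\supp g$ together. Let $a_k^-$ and $a_k^+$ be their amplitudes before and after the crossing, and consider
\[
A=\frac1M\im\sum_k\overline{a_k^-}\,a_k^+ .
\]
Each packet acquires a phase $M^{-1}\int g\wick{p'(u)}$, up to a constant factor, where the integral is along a light ray. Hence $A$ converges to an average of these ray integrals. The same principle underlies imaging by cross-correlation of ambient noise \cite{GP}. On the other hand, the Hamiltonian vector field of $A$ is the sum of an incoming and an outgoing perturbation, each with divergence of size $M$. Since $M\cdot o(1/M)\to0$, the function $F$ Poisson commutes, in a weak sense, with the ray integrals. In dimension two there is no room to spare in this count.

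We then invert the light ray transform, by an elementary special case of a support theorem of Stefanov \cite{Ste}. Next we use the divergence of the Wick constant to replace $\wick{p'(u)}$ by $u$. This gives invariance of $F$ under shifts of the velocity. To overcome the third obstacle, the whole argument is carried out in a thin slab around a null plane, where the linearised flow is bounded with overwhelming probability.

\subsection{Structure of the paper}
\begin{description}
\item[Section 2] We prove an abstract flux estimate for eigenfunctions and for functions measurable with respect to the Pinsker algebra.
\item[Section 3] We construct the measure (3.1) and the flow (3.2), set up integration by parts in a slab (3.3), and build the probes (3.4). We then prove the light ray identity (3.5), deduce invariance under shifts (3.6), and conclude (3.7).
\end{description}

\subsection{Further remarks}
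\begin{remark}
After rescaling $u$, a change of temperature only changes $P$. So does a finite change of the Wick constant. Theorem \ref{main} therefore holds at every positive temperature.
\end{remark}
\begin{remark}
The support of $g$ may be arbitrarily large, but its compactness is used in an essential way. We do not treat $g\equiv1$, on the plane or on the torus. For $m>0$ we do not prove strong mixing.
\end{remark}

\section{Flux through receding shells}

\subsection{Assumptions and definitions}
All $\sigma$-algebras are completed.

\begin{assumption}\label{A1}
$\Phi_t$ is a measurable measure preserving flow on a standard probability space, and $(\cF^+_R)_{R>0}$, $(\cF^-_R)_{R>0}$ are increasing families of $\sigma$-algebras. We let $\cF^\pm_\infty$ be the full $\sigma$-algebra.
\end{assumption}

\begin{assumption}\label{A2}
There are $\sigma$-algebras $\cC^\pm_R\subset\Phi_{\pm R}^{-1}\cF_R^\pm$, increasing in $R$, with the following properties. The limits $\cC^\pm=\bigvee_R\cC_R^\pm$ satisfy $\Phi_{\pm t}^{-1}\cC^\pm\subset\cC^\pm$ for $t\ge0$, and the translates of each of them generate the full $\sigma$-algebra.
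\end{assumption}

\begin{definition}
For $R\in\mathbb N$ and $C\in\mathbb N\cup\{\infty\}$, set
\[
\mathscr Y^\pm(R,C)=L^2\big(\Phi_{\pm R}^{-1}\cF^\pm_{R+C}\big)\ominus L^2\big(\Phi_{\pm R}^{-1}\cF^\pm_R\big).
\]
The \emph{flux} $\mathfrak f(F;R,C)$ of $F\in L^2$ is the sum of the norms of the orthogonal projections of $F$ onto $\mathscr Y^+(R,C)$ and $\mathscr Y^-(R,C)$.
\end{definition}

\subsection{The flux estimate}
\begin{proposition}\label{flux}
Let $F\in L^2$.
\begin{enumerate}
\item[(i)] If $F$ is an eigenfunction of the flow, then $\liminf_{R\to\infty}\sqrt R\,\mathfrak f(F;R,C)=0$ for every finite $C$.
\item[(ii)] If $F$ is measurable with respect to the Pinsker algebra of some $\Phi_t$, $t\neq0$, then $\mathfrak f(F;R,\infty)\to0$ as $R\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (i), $F\circ\Phi_{\pm R}$ is a unimodular multiple of $F$. The two projections therefore have norms $\|\E[F|\cF^\pm_{R+C}]-\E[F|\cF_R^\pm]\|_{L^2}$. Orthogonality of martingale increments gives $\sum_R\mathfrak f(F;R,C)^2\le4C\|F\|_{L^2}^2$, and the claim follows because $\sum1/R=\infty$.

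For (ii) we use the following theorem of Rokhlin and Sinai \cite[\S12]{Rok}. If $T$ is an automorphism, $T^{-1}\cC\subset\cC$, and the translates of $\cC$ generate, then $\cC$ contains the Pinsker algebra of $T$. Since $T$ and $T^{-1}$ have the same Pinsker algebra, $F$ is measurable with respect to both $\cC^+$ and $\cC^-$. By martingale convergence,
\[
\mathfrak f(F;R,\infty)\le\sum_\pm\|F-\E[F|\cC_R^\pm]\|_{L^2}\to0.\qedhere
\]
\end{proof}

\section{The Hamiltonian $P(\Phi)_2$-model}

We fix $r\ge1$ such that $\supp g$ lies in the open disc $B_r=B(0,r)$, and we set
\[
\eps=\frac1{8n},\qquad T=r+2,\qquad J=[-T,T],\qquad \cH^s=H^s\times H^{s-1}.
\]
Bold letters denote Cauchy data, so that $\bu=(u,v)=(u,\dt u)$. The pairing $\jb{\cdot,\cdot}$ is bilinear, in space or in space-time according to its arguments. A \emph{free solution} is a solution of $\Box_my=0$. The symplectic form is
\[
\Omega(y,u)(t)=\int_{\R^2}(y\,\dt u-u\,\dt y)\,dx .
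\]

\subsection{The measure and Wick renormalisation}
Let $\rho_*$ be the product of the Gaussian measure of covariance $(1-\Delta)^{-1}$ and white noise, with expectation $\E_*$. Let $\eta_N$ be a radial nonnegative mollifier at scale $1/N$, supported in $B_{1/N}$, and write $u_N=\eta_N*u$. We put $\wick{u_N^j}=H_j(u_N;\E_*u_N(0)^2)$, where $H_j$ is the Hermite polynomial. We let $\wick{u^j}$ be the limit along dyadic $N$, and we set
\[
V_j=\wick{p^{(j)}(u)} .
\]

We use the following standard facts about $\rho_*$; see \cite{Sim,GKOT}. The limits exist almost surely and in all moments in $W^{-\eps',q}_\loc$, for all $\eps'>0$ and $q<\infty$. All moments of a Gaussian polynomial of fixed degree are comparable. If $Z$ is a smooth centred field, jointly Gaussian with $u$, and $\kappa(x)=\E_*[Z(x)u(x)]$, then
\begin{equation}\label{wickprod}
\wick{Z^a}\,V_j=\sum_{l=0}^a\binom al\kappa^l\,\wick{Z^{a-l}p^{(j+l)}(u)} .
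\end{equation}
Covariances of Wick monomials are given by Wick's theorem. The covariance kernels among $u$ and $u_N$ are $O(1+|\log|x-x'||)$, uniformly in $N$. Finally, for a random distribution $Q$ of compact support,
\begin{equation}\label{negnorm}
\E_*\|Q\|_{H^{-\eps}}^2\les\iint|x-x'|^{2\eps-2}\,|\E_*Q(x)Q(x')|\,dx\,dx' .
\end{equation}

To treat all $m\ge0$ at once, let $\HH$ be the completion of $C_c^\infty\times C_c^\infty$ for the norm
\[
\|(h_0,h_1)\|_\HH^2=\int|\nabla h_0|^2+(m^2+g)h_0^2+h_1^2 .
\]
By Poincar\'e's inequality, $\HH\subset\cH^1_\loc$. Let $\rho_0$ be the centred Gaussian measure on $\cH^{-\eps}_\loc$ with Cameron--Martin space $\HH$. We define \eqref{rho} by
\[
\rho=Z^{-1}e^{-U}\rho_0,\qquad U(u)=\int g\,\wick{P(u)-\tfrac12u^2}\,dx ,
\]
and we write $\E$ for the expectation under $\rho$.

\begin{lemma}\label{transfer}
We have $e^{-U}\in L^q(\rho_0)$ for all $q<\infty$. For every disc $B$ there is $q_*<\infty$ such that every $G$ depending only on $\bu|_B$ satisfies
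\[
\|G\|_{L^q(\rho_0)}+\|G\|_{L^q(\rho)}\les\|G\|_{L^{q_*q}(\rho_*)} .
\]
\end{lemma}
\begin{proof}
We may assume $B\supset B_r$. Under both Gaussian measures, $u|_B$ has Cameron--Martin space $H^1(B)$. The squared norm is the energy in $B$ plus the quadratic form of an exterior Dirichlet-to-Neumann map. The two Dirichlet-to-Neumann maps differ by a bounded Fourier multiplier on $\partial B$. So the difference of the squared norms is dominated by $\|h\|^2_{L^2(B)}+\|h\|_{L^2(\partial B)}^2$. On $H^1(B)$, the $j$-th eigenvalue of this form is $O(1/j)$, and the difference is therefore Hilbert--Schmidt. By the Feldman--H\'ajek theorem \cite{Bog}, the two restrictions are equivalent, with density in $L^{1+c}$ for some $c>0$. Nelson's estimate \cite[Theorem V.7]{Sim} states that $e^{-U}\in L^q(\rho_*)$ for all $q<\infty$. H\"older's inequality concludes the proof.
\end{proof}

In particular, second moment bounds under $\rho_*$ for local polynomials of fixed degree give bounds on all moments under $\rho$. We use this without further comment.

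If $\by=(y_0,y_1)\in C_c^\infty$ and $gy_0=0$, then the shift by $\by$ does not change $U$. The Cameron--Martin formula gives
\begin{equation}\label{CM}
\E[G(\bu+\by)]=\E\big[G(\bu)\exp\big(\jb{\by,\bu}_\HH-\tfrac12\|\by\|_\HH^2\big)\big].
\end{equation}
If $y$ is a free solution with $gy(t)=0$, then $\jb{\by(t),\bu(t)}_\HH=\Omega(\dt y,u)(t)$.

\subsection{Local and global theory for \eqref{NLW}}
By duality from the fractional Leibniz rule,
\begin{equation}\label{leibniz}
\|fd\|_{W^{-\eps,a}}\les\|f\|_{W^{-\eps,b}}\|d\|_{W^{\eps,c}},\qquad \tfrac1a=\tfrac1b+\tfrac1c,\quad 1<a,b,c<\infty .
\end{equation}
Define $q_j\in[2,4]$ by $\frac1{q_j}=\frac12-\frac j{4n}$ for $0\le j\le n$. Since $H^{1-\eps}\subset W^{\eps,4n}$, we have
\begin{equation}\label{product}
\|fd\|_{W^{-\eps,q_j}}\les\|f\|_{W^{-\eps,q_{j+1}}}\|d\|_{H^{1-\eps}} .
\end{equation}
Indicators of half-planes are bounded multipliers on $H^{-\eps}$. On bounded time intervals, the retarded and advanced inverses $G^\ret,G^\adv$ of $\Box_m$ map $L^1_tH^{-\eps}$ to functions with Cauchy data in $C_t\cH^{1-\eps}$. We write
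\[
\mathcal I_{t_0}f=G^\ret(\one_{t>t_0}f)+G^\adv(\one_{t<t_0}f).
\]

A \emph{solution} of \eqref{NLW} is a function $u$ with $\bu\in C(\R;\cH^{-\eps}_\loc)$ such that $\wick{u_N^j}$ converges in $L^q_\loc(\R;W^{-\eps',q}_\loc)$ for all $j\le n$, $q<\infty$ and $\eps'>0$, and the equation holds in the sense of distributions.

Let $u,u'$ be solutions. Their difference $d=u'-u$ is a free solution plus an element of $C_tH^{1-\eps}$. On a time interval where $d\in C_tH^{1-\eps}(B_r)$, the binomial identity for Hermite polynomials gives
\begin{equation}\label{diff}
gV_j'=\sum_{l\ge0}\frac{gV_{j+l}\,d^l}{l!},\qquad \Box_md+\mathcal Wd=0,\qquad \mathcal W:=\sum_{l\ge1}\frac{gV_l\,d^{l-1}}{l!}.
\end{equation}
By \eqref{product} and Gronwall's inequality, this linear equation has a unique solution, which is the sum of its Picard series. Hence solutions are determined by their data.

The same argument gives finite speed of propagation in the following form. Suppose that, between times $t_1$ and $t_0$, the domain of dependence of $\{t_0\}\times B$ contains the cylinder over $B_r$. Then $u$ in this domain, and $gV_j$ between these times, are functions of $\bu(t_0)|_B$.

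\begin{proposition}\label{flow}
For $\rho$-almost every $\bu_0$ there is a unique solution with $\bu(0)=\bu_0$. The maps $\Phi_t\bu_0=\bu(t)$ form a measurable flow preserving $\rho$.
\end{proposition}
\begin{proof}
We follow the scheme of \cite{Bou,DD,OT}. Let $S_t$ be the linear flow of $\Box_m+g$. It is unitary on $\HH$, so it preserves $\rho_0$. Therefore the Wick powers of $S_t\bu_0$ converge almost surely in the required spaces. By \eqref{product}, the equation for $\mathbf d=\bu-S_t\bu_0$ is locally well-posed in $\cH^{1-\eps}$, and $\mathbf d$ continues as long as this norm stays bounded. Applying \eqref{leibniz} with $\eps'$ in place of $\eps$ gives $\mathbf d\in C_t\cH^{1-\eps'}$ for all $\eps'>0$. So the Wick powers of $u$ converge as well.

Define $U_N$ by replacing $u$ with $u_N$ in $U$. The equation $(\Box_m+g)u=-\nabla U_N(u)$ has a global flow $\Phi^N_t$, by Gronwall's inequality for $\frac12\|\mathbf d\|_\HH^2+U_N(u)-\inf U_N$. This flow is the Lie--Trotter limit of $S_\tau$ and the maps $v\mapsto v-\tau\nabla U_N(u)$. The latter have Cameron--Martin factors
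\[
\exp\big(\tau\jb{\nabla U_N,v}-\tfrac{\tau^2}2\|\nabla U_N\|_{L^2}^2\big),
\]
whose product converges to $\exp(U_N\circ\Phi^N_t-U_N)$. Let $\rho_N\propto e^{-U_N}\rho_0$. Fatou's lemma gives $(\Phi_t^N)_\#\rho_N\le\rho_N$, and equality follows since both are probability measures.

By this invariance and Duhamel's formula, on any bounded time interval the $C_t\cH^{1-\eps}$ norm of $\mathbf d^N=\Phi^N_t\bu_0-S_t\bu_0$ is bounded in $L^1(\rho_N)$, uniformly in $N$. Nelson's estimate is uniform in $N$, so $\rho_N\to\rho$ in total variation. Hence the $\liminf$ of these norms is finite almost surely. The local theory gives $\mathbf d^N\to\mathbf d$ on compact subintervals of the lifespan of $\mathbf d$. Thus $\mathbf d$ is global, and invariance passes to the limit.
\end{proof}

Given $x^\pm\in\R^2$, let $\cF_R^\pm$ be generated by $\bu_0|_{B(x^\pm,R)}$. Let $\cC_R^\pm$ be generated by the restriction of $u$ to
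\[
\{(t,x):\ |x^\pm|+r<\pm t<R,\ |x-x^\pm|<\pm t\}.
\]
Assumptions \ref{A1} and \ref{A2} hold by finite speed of propagation.

\begin{definition}
A bounded measurable function $F$ is \emph{non-radiating} if, for all $x^\pm$,
\begin{itemize}
\item when $m>0$, $\liminf_R\sqrt R\,\mathfrak f(F;R,C)=0$ for every finite $C$;
\item when $m=0$, $\liminf_R\mathfrak f(F;R,\infty)=0$.
\end{itemize}
\end{definition}

The rest of the paper proves the following rigidity statement.

\begin{theorem}\label{rigid}
If $F\circ\Phi_t$ is non-radiating for every $t\in\R$, then $F$ is almost surely constant.
\end{theorem}

\subsection{Integration by parts in a thin slab}
Let $0<w<1$, and set
\[
\xi=t-x_1,\qquad \cS=\{|\xi|<w\},\qquad W_j=\one_\cS\,gV_j .
\]
The function $\xi$ is nondecreasing along future directed causal curves. We regard $W=(W_j)_{0\le j\le n}$ as an element of the space $\mathbb W$ of families in $\prod_jL^2(J;W^{-\eps,q_j})$ with spatial support in $\supp g$. With the $\ell^2$ product norm, $\|W\|^2$ is a $C^1$ function on $\mathbb W$.

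A smoothly localised indicator of a strip of width $2w$ has $L^8$ modulus of continuity $\les\min(|h|,w)^{1/8}$. Since $\eps<1/16$, its $W^{\eps,8}$ norm is $O(w^{1/16})$. By \eqref{leibniz}, invariance and Markov's inequality,
\begin{equation}\label{small}
\rho(\|W\|\ge\delta)\les_\delta w^4\qquad\text{for every }\delta>0 .
\end{equation}

We next introduce coordinates adapted to the slab. Let
\[
\cG f=G^\ret(\one_{\xi>0}f)+G^\adv(\one_{\xi<0}f),\qquad z=u+\cG(gV_0),\qquad \Xi=(z,W).
\]
Then $z$ is a free solution, which we identify with its data at time $0$. Sources outside the slab do not contribute to $\cG$ inside it, so
\begin{equation}\label{uslab}
u=z-\cG W_0\quad\text{on }\cS .
\end{equation}

\begin{lemma}\label{generate}
The random variable $z$ generates the full $\sigma$-algebra.
\end{lemma}
\begin{proof}
It suffices to show that $z$ determines the solution. If $z=z'$, then $d=u'-u\in C_tH^{1-\eps}$ and $d=-\cG(\mathcal Wd)$, with $\mathcal W$ as in \eqref{diff}. The retarded and advanced parts $d_\pm$ of the right hand side are supported in $\{\pm\xi\ge0\}$. Hence $d_+=-G^\ret(\mathcal Wd_+)$, and $d_+=0$ for $t<-r$. Gronwall's inequality gives $d_+=0$. In the same way $d_-=0$.
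\end{proof}

Call $(t_0,y)$ \emph{admissible} if $y$ is a free solution with data in $C_c^\infty$, $gy(t_0)=0$, and $y$ vanishes on the intersection of $\R\times B_r$ with
\[
\mathcal O=\{t>t_0,\ \xi<-w\}\cup\{t<t_0,\ \xi>w\}.
\]
For real $y$, let $\Theta_\lambda\bu_0=\Phi_{-t_0}(\Phi_{t_0}\bu_0+\lambda\by(t_0))$. By \eqref{CM}, these maps form a group of non-singular transformations. The next lemma shows that their action on $\Xi$ involves only the slab.

\begin{lemma}\label{shift}
There is $\delta>0$, independent of $w$ and of the admissible pair $(t_0,y)$, with the following property. If $\|\lambda y\|_{C(J;H^{1-\eps})}\le\delta$, then almost surely on $\{\|W\|\le8\delta\}$,
\begin{equation}\label{Psi}
\Xi\circ\Theta_\lambda=\Big(z+d+\cG\cN,\ \Big(\sum_{l\ge0}\frac{W_{j+l}\,d^l}{l!}\Big)_j\Big),\qquad \|W\circ\Theta_\lambda\|\le2\|W\| .
\end{equation}
Here $d$ is the solution of
\begin{equation}\label{deq}
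d=\lambda y-\mathcal I_{t_0}\cN,\qquad\cN=\sum_{l\ge1}\frac{W_l\,d^l}{l!}.
\end{equation}
It is a smooth function of $(\lambda,W)$, with bounded first derivatives, with values in $C(J;H^{1-\eps})$.
\end{lemma}
\begin{proof}
For small $\delta$, \eqref{product} shows that \eqref{deq} is solved by contraction, with $\|d\|_{C(J;H^{1-\eps})}\le2\delta$. This gives the smoothness, and it shows that the inequality in \eqref{Psi} follows from the identity.

Let $u'$ be the shifted solution and $\widetilde\cN=g(V_0'-V_0)$. Then $u'-u=\lambda y-\mathcal I_{t_0}\widetilde\cN$. The operator $\mathcal I_{t_0}$ preserves the property of vanishing on $\mathcal O$. So the Picard series for \eqref{diff} shows that $\widetilde\cN=0$ on $\mathcal O$. Therefore $\cN_o=(1-\one_\cS)\widetilde\cN$ is supported in
\[
\{t\ge t_0,\ \xi\ge w\}\cup\{t\le t_0,\ \xi\le-w\}.
\]
It follows that $\mathcal I_{t_0}\cN_o=\cG\cN_o$, and that this function vanishes on $\cS$. Thus $u'-u+\cG\cN_o$ agrees with $u'-u$ on $\cS$ and solves \eqref{deq}. By uniqueness it equals $d$. The identity now follows from \eqref{diff} and $z'-z=u'-u+\cG\widetilde\cN$.
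\end{proof}

We fix this $\delta$. Let $\cD$ be the class of \emph{test functions} $\phi=\varphi(\mathbf z(0)|_{B_K},W)$, where $K\ge r$ is arbitrary and $\varphi\in C^1(\cH^{-\eps}(B_K)\times\mathbb W)$. We require that $\varphi$ and $d\varphi$ grow at most polynomially, and that $\varphi=0$ for $\|W\|\ge4\delta$. For a solution $\sd$ of $(\Box_m+W_1)\sd=0$, put
\[
\partial_\sd\phi=d\varphi(\Xi)\big[\sd+\cG(W_1\sd),\ (W_{j+1}\sd)_j\big].
\]
This expression is linear in $\sd$, and we allow $\sd$ to be random or complex. It satisfies
\begin{equation}\label{dbound}
|\partial_\sd\phi|\le C_\phi\,\|(\sd,\dt\sd)\|_{C(J;\cH^{1-\eps}(B_K))},
\end{equation}
where the random variable $C_\phi$ has all moments and vanishes for $\|W\|\ge4\delta$.

Let $\mathfrak l(u)$ be the pairing of $\bu(t)$ with smooth functions compactly supported in the section of $\cS$ at time $t$. By \eqref{uslab}, it is a bounded linear function of $\Xi$, and $\partial_\sd\mathfrak l(u)=\mathfrak l(\sd)$. The class $\cD$ is stable under multiplication by polynomials in such functionals.

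Let $G_W^\ret,G_W^\adv$ be the inverses of $\Box_m+W_1$. They are transposes of each other. For $\|W\|\le8\delta$ they obey the same bounds as $G^\ret,G^\adv$. For a free solution $y$ and a source $f\in L^1(J;H^{-\eps})$, define
\begin{gather*}
\sd^+[y]=y-G_W^\adv(W_1y),\qquad \sd^-[y]=y-G_W^\ret(W_1y),\\
D^\pm_y=\partial_{\sd^\pm[y]},\qquad X_f=\partial_{(G_W^\ret-G_W^\adv)f}.
\end{gather*}
Thus $\sd^\pm[y]=y$ for $\pm t\ge T$, and
\begin{equation}\label{inout}
D_y^+-D_y^-=X_{W_1y}.
\end{equation}

\begin{lemma}\label{ibp}
Let $(t_0,y)$ be admissible, with $y$ real. Let $\sd$ solve $(\Box_m+W_1)\sd=0$ with data $\by(t_0)$ at time $t_0$, and put $\mathcal E=\Omega(\dt y,u)(t_0)$. For bounded $F$, consider the identity
\begin{equation}\label{IBP}
\E[F(\partial_\sd\phi-\phi\,\mathcal E)]=0\qquad\text{for all }\phi\in\cD .
\end{equation}
\begin{enumerate}
\item[(i)] If $F\circ\Theta_\lambda=F$ for all $\lambda$, then \eqref{IBP} holds.
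\item[(ii)] Suppose that $\by(t_0)=(0,\gamma)$ with $\{t_0\}\times\supp\gamma\subset\cS$, and that $\|y\|_{C(J;H^{1-\eps})}\le\delta$. If \eqref{IBP} holds, then $F\circ\Theta_1=F$ almost surely on $\{\|W\|<\delta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{shift} to $\Theta_\lambda$ and to its inverse. For small $\lambda$, the function $\phi\circ\Theta_\lambda$ vanishes on $\{\|W\|>8\delta\}$ and is given by \eqref{Psi} elsewhere. Its derivative at $\lambda=0$, in $L^2(\rho)$, is therefore $\partial_\sd\phi$. Differentiating \eqref{CM} gives (i).

For (ii), take $K$ so large that $\mathcal E=\jb{\gamma,v(t_0)}$ is a linear function of $(\mathbf z(0)|_{B_K},W)$. Let $\varphi$ have bounded support contained in $\{\|W\|<\delta\}$. For $|\lambda|\le1$, set
\[
\phi_\lambda=(\phi\circ\Theta_\lambda)\exp\big(-\lambda\mathcal E-\tfrac12\lambda^2\|\gamma\|_{L^2}^2\big).
\]
This function vanishes for $\|W\|\ge2\delta$. Inserting a cut-off in $\|W\|^2$ and using \eqref{Psi}, we see that $\phi_\lambda\in\cD$. The group property gives $\partial_\lambda\phi_\lambda=\partial_\sd\phi_\lambda-\mathcal E\phi_\lambda$. Hence $\E[F\phi_\lambda]$ is constant in $\lambda$. By \eqref{CM}, it equals $\E[(F\circ\Theta_{-\lambda})\phi]$. We take $\lambda=-1$ and conclude by Lemma \ref{generate}.
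\end{proof}

\subsection{Construction of the probes}
In this subsection and the next, constants may depend on $w$. Let
\[
\ell=8r^2/w,\qquad x^\pm=\mp\ell e_1,\qquad\mathcal R=\{|x_1|<w/8,\ |x_2|<r+1\}.
\]
Choose open arcs $e_1\in I_0\Subset I_1$ of the unit circle such that $(\ell+2T+1)|\theta-e_1|\le w/32$ on $I_1$. Let $\Pi$ be a smooth real function, supported in $\{\frac12<|q|<4,\ q/|q|\in I_1\}$ and equal to $1$ near $\{1\le|q|\le2,\ q/|q|\in\overline{I_0}\}$.

Fix an arc $I\subset I_0$ and a real $\alpha\in C_c^\infty(\mathcal R)$. For $M$ large and $|s|\le w/32$, the probes are the free solutions
\[
h_k(t)=e^{-i(t+s)\omega(D)}\,\Pi(D/M)\big(\alpha e^{ik\cdot x}\big),\qquad\omega(q)=\sqrt{m^2+|q|^2}.
\]
The index $k$ ranges over $\{k\in\mathbb Z^2: M\le|k|\le2M,\ k/|k|\in I\}$. Expanding $\omega$ around $k$, we find that for $t\in J$,
\begin{equation}\label{wkb}
h_k=e^{ik\cdot x-i(t+s)\omega(k)}\Big(\alpha\big(x-(t+s)\tfrac k{|k|}\big)+O(M^{-1})\Big).
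\end{equation}
The error and its time derivatives are estimated in the Schwartz class. The functions $\alpha e^{ik\cdot x}$ are almost orthogonal, so for $\sigma\in\R$,
\begin{equation}\label{bessel}
\Big\|\sum_kc_k\,\dt^jh_k(t)\Big\|_{H^\sigma}\les M^{\sigma+j}\|c\|_{\ell^2}.
\end{equation}

We call a quantity \emph{negligible} if it is $O(M^{-N})$ for every $N$, uniformly in $k$, $s$ and the parameter $R$ below. For random variables this is meant in every $L^q(\rho)$. We write $\simeq$ for equality up to negligible terms.

Let $\psi(t,x)$ be smooth, supported in $\cS\cap\{|x_2|<r+3\}$, and equal to $1$ on $\{|\xi|\le w/2,\ |x_2|\le r+2\}$. By non-stationary phase, $(1-\psi)h_k$ and its time derivatives are negligible in the Schwartz class for $t\in J$.

\begin{lemma}\label{probe}
There is $c>0$ such that, whenever $R\ge T$ and $m^2R\le cM^2$, there are admissible pairs $(\pm R,y_k^\pm)$ with the following properties.
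\begin{enumerate}
\item[(i)] The data $\by_k^\pm(\pm R)$ vanish on $B(x^\pm,R)$. If $m>0$, they are supported in $B_{R+r+5}$.
\item[(ii)] The difference $y_k^\pm-h_k$ is negligible in $C^\infty_\loc(\R^3)$, and its data at time $\pm T$ are negligible in $\HH$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat the sign $+$; the other case is symmetric. In polar coordinates, $h_k(R,x)$ is the integral over $x'\in\mathcal R$ and $\theta\in I_1$ of a bounded function times
\[
\int_0^\infty e^{-i\tau\sigma-i(R+s)(\omega(\tau\theta)-\tau)}\,\Pi(\tau\theta/M)\,\tau\,d\tau,\qquad\sigma=R+s-(x-x')\cdot\theta .
\]
Let $R'=R+\ell-w/2$, and write $x=x^++\varrho\hat x$ with $|\hat x|=1$ and $\varrho\le R'$. By the choice of $I_1$,
\[
\sigma\ge w/4+(R'-\varrho)+\varrho(1-\hat x\cdot\theta).
\]
The $j$-th derivative in $\tau$ of the second term of the phase is $O(m^2RM^{-1-j})=O(cM^{1-j})$. For small $c$, integration by parts bounds the integral by $M^2(M\sigma)^{-N}$. Integrating in $\theta$, we see that $h_k$ and each of its derivatives at $(R,x)$ are
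\[
O\big(M^{-N}(1+R'-\varrho)^{-2}(1+\varrho)^{-1/2}\big).
\]
So $\mathbf h_k(R)$ is negligible in every Sobolev norm on $B(x^+,R')$, uniformly in $R$.

If $m>0$, then $\mathbf h_k(R)$ is also negligible outside $B_{R+r+4}$. This follows from finite speed of propagation for the data $\psi\mathbf h_k(0)$ and conservation of energy for the remainder. If $m=0$, it is negligible outside some large disc, since it is a Schwartz function.

We define $\by_k^+(R)$ by smoothly cutting off $\mathbf h_k(R)$ in these two regions, so that it has compact support and vanishes on $B(x^+,R+\ell-3w/4)$. This gives (i). Then $y_k^+=0$ on $\{t\le R,\ |x-x^+|<t+\ell-3w/4\}$. For $x\in B_r$ we have $|x-x^+|\le\ell+x_1+w/8$, so this cone contains $\{t\le R,\ x\in B_r,\ \xi>w\}$. The other component of $\mathcal O$ does not meet $\R\times B_r$. Hence the pair is admissible.

By conservation of energy, $\nabla_{t,x}(y_k^+-h_k)$ and $m(y_k^+-h_k)$ are negligible in all Sobolev norms at all times. On $\{T\}\times B_r$, the function $y_k^+$ vanishes and $h_k$ is negligible. Together these give (ii).
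\end{proof}

For $t\in J$, define the amplitudes
\[
a_k(t)=\int\psi\,(h_k\,v-u\,\dt h_k)\,dx,\qquad b_k(t)=\partial_sa_k(t),
\]
and write $a_k^\pm=a_k(\pm T)$, $b_k^\pm=b_k(\pm T)$. Note that $\partial_sh_k=\dt h_k$. By \eqref{NLW},
\begin{equation}\label{amp}
a_k(t)-a_k(t')\simeq-\int_{t'}^t\jb{h_k,gV_0}\,d\tau,\quad a_k^+-a_k^-\simeq-\jb{h_k,W_0},\quad b_k^+-b_k^-\simeq-\jb{\dt h_k,W_0}.
\end{equation}
We also define the random free solutions $Z^\pm$ and the profile $\zeta^s$ by
\[
Z^\pm=\frac1M\im\sum_k\overline{a_k^\pm}\,h_k,\qquad\zeta^s(t,x)=-\int_I\alpha^2\big(x-(t+s)\theta\big)\,d\theta .
\]

\begin{lemma}\label{gauss}
The following statements hold in every $L^q(\rho)$ as $M\to\infty$, uniformly in $s$.
\begin{enumerate}
\item[(i)] In $C(J;\cH^{1-\eps})$, the data of $Z^\pm$ are $O(M)$, and those of $Z^+-Z^-$ tend to $0$.
\item[(ii)] In $L^1(J;H^{-\eps})$, we have $Z^\pm W_j\to\zeta^sW_{j+1}$ for $j=0,1$, and $(\dt Z^\pm)W_0=O(M)$.
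\item[(iii)] We have $\sum_k\big(\overline{a_k^\pm}\,b_k^\pm-\Omega(\bar h_k,h_k)\big)=O(M^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By invariance and Lemma \ref{transfer}, expressions involving a single time $t$ may be estimated as if $\bu(t)$ had law $\rho_*$. Removing $\psi$ then causes negligible errors. By \eqref{wkb}, all covariances between $a_k(t),M^{-1}b_k(t)$ and $a_l(t),M^{-1}b_l(t)$, with or without complex conjugates, are $O((1+|k-l|)^{-3})$. Moreover,
\[
\E_*[\bar a_kb_k]\simeq\jb{\bar h_k,\dt h_k}+\jb{\dt\bar h_k,(1-\Delta)^{-1}\dt^2h_k}=\Omega(\bar h_k,h_k)+O(M^{-1}).
\]
So the sum in (iii) has mean $O(M)$ and, by Wick's theorem, variance $O(M^4)$. This proves (iii).

Next, $\|a(t)\|_{\ell^2}=O(M)$. By \eqref{amp} and the dual of \eqref{bessel}, up to negligible terms,
\begin{equation}\label{slow}
\sup_{t,t'\in J}\|a(t)-a(t')\|_{\ell^2}\les M^{\eps/2}\|gV_0\|_{L^1(J;H^{-\eps/2})}.
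\end{equation}
Together with \eqref{bessel}, these two bounds give (i).

For (ii), let $\tilde h_k$ be either $h_k$ or $M^{-1}\dt h_k$, and put
\[
Z(t)=\frac1M\im\sum_k\overline{a_k(t)}\,\tilde h_k(t).
\]
By \eqref{slow} and \eqref{bessel}, $Z$ differs from $Z^\pm$, respectively from $M^{-1}\dt Z^\pm$, by $O(M^{-\eps/2})$ in $C(J;H^{1-\eps})$. By \eqref{leibniz}, it therefore suffices to study $Z\,gV_j$ at a fixed time. We have
\[
\E_*[\bar a_k\,u]\simeq-(1-\Delta)^{-1}\dt\bar h_k=-\frac i{|k|}\bar h_k+O(M^{-2})\quad\text{in }L^2\cap L^\infty .
\]
Hence the kernels $\E_*[Z(x)Z(x')]$ and $\E_*[Z(x)u(x')]$ are uniformly bounded. By \eqref{bessel}, they are $O(M^{-1})$ in $L^2(dx\,dx')$. Wick's theorem, \eqref{negnorm} and dominated convergence now show that $g\wick{Z\,p^{(j)}(u)}\to0$ in $H^{-\eps}$. By \eqref{wickprod}, what remains of $Z\,gV_j$ is $\kappa\,gV_{j+1}$, where $\kappa(x)=\E_*[Z(x)u(x)]$. The oscillating factors in \eqref{wkb} cancel in $\kappa$, so $\kappa$ is bounded in $C^1$. When $\tilde h_k=h_k$, it is a Riemann sum:
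\[
\kappa=-\frac1M\sum_k\frac{|h_k|^2}{|k|}+O(M^{-1})\longrightarrow\zeta^s\quad\text{in }C^1 .
\]
Multiplying by $\one_\cS$ and integrating in time gives (ii).
\end{proof}

\subsection{The light ray identity}
For bounded $F$ and real $\phi\in\cD$, define
\[
\Lambda_\phi(f)=\E\big[F\big(X_{fW_2}\phi+\phi\,\jb{\dt f,W_1}\big)\big],\qquad f\in C^\infty(\R^3).
\]
This is a distribution supported in $J\times\supp g$. For $f$ supported in $\cS$, it is a weak form of the Poisson bracket of $F$ with $\iint fg\wick{p'(u)}$.

\begin{proposition}\label{ray}
If $F$ is non-radiating, then $\Lambda_\phi=0$ on $\{|\xi|<w/8\}$.
\end{proposition}
\begin{proof}
Consider the random variables
\[
Y^\pm=\frac1M\im\sum_k\Big(D^\pm_{h_k}\big(\phi\,\overline{a_k^\mp}\big)-\phi\,\overline{a_k^\mp}\,b_k^\pm\Big).
\]

\smallskip\noindent\emph{Step 1: $\|Y^\pm\|_{L^2(\rho)}\les M$.}
Let $\mathfrak t_k^\pm=\jb{\bar h_k,W_1\sd^\pm[h_k]}$. Integrating the time derivative of $\Omega(\bar h_k,\sd^\pm[h_k])$ over $J$, we get
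\[
D_{h_k}^\pm\overline{a_k^\mp}\simeq\Omega(\bar h_k,h_k)\pm\mathfrak t_k^\pm\quad\text{on }\{\|W\|\le4\delta\}.
\]
Together with \eqref{amp}, this gives
\[
Y^\pm\simeq D^\pm_{Z^\mp}\phi+\frac\phi M\im\sum_k\big(\Omega(\bar h_k,h_k)-\overline{a_k^\mp}\,b_k^\mp\big)\pm\phi\,\jb{\dt Z^\mp,W_0}\pm\frac\phi M\sum_k\im\mathfrak t_k^\pm .
\]
The first three terms are $O(M)$, by \eqref{dbound} and Lemma \ref{gauss}. For the last one, note that $\jb{\bar h_k,W_1h_k}$ is real. On $\{\|W\|\le4\delta\}$ we therefore have
\[
\sum_k|\im\mathfrak t_k^\pm|\les\sum_k\|W_1h_k\|_{L^1H^{-\eps}}^2\les\sum_k\|e^{ik\cdot x}W_1\|^2_{L^2H^{-\eps}}\les M^2 .
\]
In the last inequality we used $\sum_{|k|\le2M}(1+|q+k|)^{-2\eps}\les M^2(1+|q|)^{-2\eps}$.

\smallskip\noindent\emph{Step 2: $\E[FY^\pm]\to0$ along a sequence $M\to\infty$, uniformly in $s$.}
For $R$ as in Lemma \ref{probe}, let
\[
\widetilde Y^\pm=\frac1M\im\sum_k\Big(D^\pm_{y_k^\pm}\big(\phi\,\overline{a_k^\mp}\big)-\phi\,\overline{a_k^\mp}\;\Omega(\dt y_k^\pm,u)(\pm R)\Big).
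\]
Since $y_k^\pm$ vanishes on $B_r$ between times $\pm T$ and $\pm R$, we have
\[
\Omega(\dt y_k^\pm,u)(\pm R)=\jb{\by_k^\pm(\pm T),\bu(\pm T)}_\HH .
\]
Thus $\widetilde Y^\pm\simeq Y^\pm$, by Lemma \ref{probe}(ii) and \eqref{dbound}.

Every function of $\bu(\pm R)|_{B(x^\pm,R)}$ is unchanged by the shifts associated with the real and imaginary parts of $y_k^\pm$. By Lemma \ref{ibp}(i), $\widetilde Y^\pm$ is orthogonal to all such functions. So $\widetilde Y^\pm\in\mathscr Y^\pm(R,\infty)$.

If $m>0$, then $\widetilde Y^\pm$ is determined by $\bu(\pm R)|_{B_{R+r+5}}$ and by the restriction of $u$ to a fixed compact subset of space-time. By finite speed of propagation, $\widetilde Y^\pm\in\mathscr Y^\pm(R,C)$ for a finite $C$ independent of $M$, $R$ and $s$. With $C=\infty$ in the case $m=0$, Step 1 gives
\[
|\E[FY^\pm]|\les M\,\mathfrak f(F;R,C)+M^{-1}.
\]
If $m>0$, we take $M=m\sqrt{R/c}$ along a sequence on which $\sqrt R\,\mathfrak f\to0$. If $m=0$, we choose for each $M$ an $R$ with $\mathfrak f\le M^{-2}$.

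\smallskip\noindent\emph{Step 3: the limit of $Y^+-Y^-$.}
Since $G_W^\ret$ and $G_W^\adv$ are real and are transposes of each other, $\mathfrak t_k^+=\overline{\mathfrak t_k^-}$. Hence the terms in which the derivative falls on an amplitude cancel in $Y^+-Y^-$. Put $A=M^{-1}\im\sum_k\overline{a_k^-}\,a_k^+$. Then
\[
\partial_sA=\frac1M\im\sum_k\big(\overline{a_k^-}\,b_k^+-\overline{a_k^+}\,b_k^-\big),\qquad A\simeq-\jb{Z^-,W_0},
\]
where the second relation follows from \eqref{amp}. Using \eqref{inout}, we obtain
\[
Y^+-Y^-\simeq X_{Z^-W_1}\phi+D^-_{Z^--Z^+}\phi-\phi\,\partial_sA .
\]
By Lemma \ref{gauss}, the first term converges to $X_{\zeta^sW_2}\phi$, the second converges to $0$, and $A\to-\jb{\zeta^s,W_1}$. Multiply by $F\beta(s)$ with $\beta\in C_c^\infty((-w/32,w/32))$, integrate by parts in $s$, and take expectations. By Step 2,
\[
\int\beta(s)\,\Lambda_\phi(\zeta^s)\,ds=0 .
\]
Hence $\Lambda_\phi(\zeta^0)=0$. Shrinking $I$ to a point and polarising in $\alpha$, we conclude that
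\begin{equation}\label{lightray}
\Lambda_\phi\big(\alpha(x-t\theta)\big)=0\qquad\text{for all }\theta\in I_0\text{ and }\alpha\in C_c^\infty(\mathcal R).
\end{equation}

\smallskip\noindent\emph{Step 4: inversion.}
Let $\mathfrak m_l(\alpha)=\Lambda_\phi(t^l\alpha(x-te_1))$. This is a distribution on $\mathcal R$ which vanishes for $|x_2|>r$. By \eqref{lightray}, $\mathfrak m_0=0$. For $\theta=(\sqrt{1-b^2},b)$, we have
\[
\partial_b^l\,\alpha(x-t\theta)\big|_{b=0}=(-t)^l\,\partial_2^l\alpha(x-te_1)+\sum_{j<l}t^j\alpha_j(x-te_1)
\]
for some $\alpha_j\in C_c^\infty(\mathcal R)$. If $\mathfrak m_j=0$ for all $j<l$, then \eqref{lightray} gives $\partial_2^l\mathfrak m_l=0$, and the support property forces $\mathfrak m_l=0$. So all the $\mathfrak m_l$ vanish. Polynomials are dense in $C^\infty(\R)$, and the proposition follows.
\end{proof}

\subsection{Invariance under shifts of the velocity}
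Proposition \ref{ray} concerns forces of the form $fg\wick{p''(u)}$. We now choose $f$ at random so that this force becomes deterministic in the limit.

\begin{lemma}\label{additive}
Let $F$ be non-radiating, $\phi\in\cD$ and $\chi\in C_c^\infty(\{|\xi|<w/8\})$. Then
\[
\E\big[F\big(X_{g\chi}\phi-\phi\,\jb{g\chi,\dt u}\big)\big]=0 .
\]
\end{lemma}
\begin{proof}
By a partition of unity, we may assume that $\chi$ is supported in an open box $J'\times Q\subset\{|\xi|<w/8\}\cap(J\times\R^2)$. Let $\kappa_N=\E_*[u_N(x)u(x)]$, which is comparable to $\log N$. For $N>2/w$, set
\[
f_N=\kappa_N^{2-n}\,\chi\,\wick{u_N^{n-2}} .
\]
We claim that Proposition \ref{ray} extends to this random function:
\begin{equation}\label{random}
\E\big[F\big(X_{f_NW_2}\phi+\phi\,\jb{\dt f_N,W_1}\big)\big]=0 .
\end{equation}

Expanding in Fourier series in $x$, we write $f_N$ as a rapidly convergent sum of terms $e(x)c(t)$. Here $e\in C_c^\infty(Q)$ is deterministic, and $c$ is $C^1$ and compactly supported in $J'$. For each $t$, $c(t)$ is a polynomial in $\Xi$ that depends only on the position $u_N(t)$. It suffices to treat one such term.

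Let $\beta_\nu$ be a mollifier supported in $[-\nu,\nu]$. Apply Proposition \ref{ray} with the test function $\phi\,c(t')$ and with $f=\beta_\nu(t-t')e(x)$, and integrate in $t'$. We obtain \eqref{random} for $e\cdot(\beta_\nu*c)$, up to the error
\[
\int\E\big[F\phi\,X_{f_{t'}}c(t')\big]\,dt',\qquad f_{t'}=\beta_\nu(\cdot-t')\,e\,W_2 .
\]
The functions $G_W^\ret f_{t'}$ and $G_W^\adv f_{t'}$ vanish at times $t'-\nu$ and $t'+\nu$ respectively. Their time derivatives are $O(\|f_{t'}\|_{L^1H^{-\eps}})$ in $H^{-\eps}$. So their values at time $t'$ are $O(\nu\|f_{t'}\|_{L^1H^{-\eps}})$ in $H^{-\eps}$. Since $c(t')$ depends only on the position, the error is $O(\nu)$. Letting $\nu\to0$ proves \eqref{random}.

We now let $N\to\infty$. By \eqref{negnorm}, Wick monomials in $u_N$ and $u$ are bounded in $L^q(\rho;H^{-\eps}_\loc)$, uniformly in $N$. Hence \eqref{wickprod} gives
\[
\kappa_N^{2-n}\,\wick{u_N^{n-2}}\,V_j\to V_{j+n-2}\quad\text{in }L^q(\rho;H^{-\eps}_\loc).
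\]
Here $V_n=c_*$ is a positive constant, and $V_{n-1}-c_*u$ is constant. Therefore $X_{f_NW_2}\phi\to c_*X_{g\chi}\phi$. The part of $\jb{\dt f_N,W_1}$ in which the derivative falls on $\chi$ converges to $-c_*\jb{g\chi,\dt u}$. The remaining part is
\[
(n-2)\int\jb{v(t),\eta_N*\Upsilon_N(t)}\,dt,\qquad\Upsilon_N=\kappa_N^{2-n}\,\chi g\,\wick{u_N^{n-3}}\,V_1 .
\]

By \eqref{wickprod}, $\Upsilon_N$ is a sum over $0\le l\le n-3$ of $\kappa_N^{l+2-n}\chi g$ times a Wick polynomial of degree $2(n-2-l)$. In particular, $\Upsilon_N(t)\to0$ in $L^2(\rho;H^{-\eps})$. A localised Wick polynomial of degree $2j$, convolved with $\eta_N$, has mean square $L^2$ norm
\[
\les\int(\eta_N*\eta_N)(x)\,(1+|\log|x||)^{2j}\,dx\les(\log N)^{2j}.
\]
So $\eta_N*\Upsilon_N(t)$ is bounded in $L^2(\rho;L^2)$, and it converges weakly to $0$ in this space. It is a function of $u(t)$, and $v(t)$ is a white noise independent of $u(t)$. Pairing with $v(t)$ is therefore an isometry into $L^2(\rho)$, and $\jb{v(t),\eta_N*\Upsilon_N(t)}$ converges weakly to $0$. By dominated convergence in $t$, this part does not contribute to the limit of \eqref{random}.
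\end{proof}

\begin{proposition}\label{velocity}
Suppose that $F\circ\Phi_t$ is non-radiating for every $t$. Then, for every $\gamma\in C_c^\infty(\{g>0\})$, we have $F(u,v+\gamma)=F(u,v)$ almost surely.
\end{proposition}
\begin{proof}
By iteration, we may assume that $\|\gamma\|_{L^2}$ is smaller than a fixed constant, independent of $w$. Using a partition of unity in $x_1$, write $\gamma$ as a sum of $O(1/w)$ functions $\gamma_i$, with $\gamma_i$ supported in $\{|x_1-t_i|<w/16\}$ and $|t_i|\le r+1$. The $\gamma_i$ and their partial sums have $L^2$ norm at most $\|\gamma\|_{L^2}$. Let $y_i$ be the free solution with data $(0,\gamma_i)$ at time $t_i$. Then $(t_i,y_i)$ is admissible, and $\|y_i\|_{C(J;H^{1-\eps})}\le\delta$.

Apply Lemma \ref{additive} to $F\circ\Phi_{t_i}$ with $g\chi=\beta_\nu(t-t_i)\gamma_i$, and let $\nu\to0$. This gives \eqref{IBP} for the pair $(t_i,y_i)$. By Lemma \ref{ibp}(ii), invariance and \eqref{small},
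\[
\rho\big(F(u,v+\gamma_i)\ne F(u,v)\big)\les w^4 .
\]
The Cameron--Martin densities of the partial sums are uniformly bounded in $L^2(\rho)$. Telescoping and using the Cauchy--Schwarz inequality, we get
\[
\rho\big(F(u,v+\gamma)\ne F(u,v)\big)\les w^{-1}w^2=w .
\]
The implicit constant does not depend on $w$, and we let $w\to0$.
\end{proof}

\subsection{Ergodicity and the Kolmogorov property}
\begin{proof}[Proof of Theorem \ref{rigid}]
Let $F_t=F\circ\Phi_{-t}$. Proposition \ref{velocity} applies to each $F_t$. Since Cameron--Martin shifts act continuously in measure, $F_t$ does not depend on the restriction of $v$ to $\{g>0\}$. We first deduce that the nonlinear flow acts on $F$ in the same way as the linear flow $S_t$ of $\Box_m+g$.

Define $\widetilde U_N$ like $U_N$, but with $g$ restricted to the points at distance more than $2/N$ from $\{g=0\}$. Then $\nabla\widetilde U_N\in C_c^\infty(\{g>0\})$. Moreover, $\widetilde U_N\to U$ in every $L^q(\rho)$, and the same is true of $\nabla\widetilde U_N\to\nabla U=g(V_0-u)$ when tested against a smooth function.

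Let $\mathsf e_0(\bu)=\exp(i\jb{f_0,u}+i\jb{f_0',v})$ with real $f_0,f_0'\in C_c^\infty$. Then $\mathsf e_t=\mathsf e_0\circ S_{-t}$ has the same form, with coefficients $f_t,f_t'$. For $\vartheta\in C_c^\infty(\R)$, the chain rule along solutions and the invariance of $\rho$ give
\[
\E\big[F_\tau\mathsf e_\tau\vartheta(\widetilde U_N)\big]\Big|_{\tau=0}^{t}
=\int_0^t\E\Big[F_\tau\mathsf e_\tau\Big(\vartheta'(\widetilde U_N)\jb{\nabla\widetilde U_N,v}-i\vartheta(\widetilde U_N)\jb{f_\tau',\nabla U}\Big)\Big]d\tau .
\]
For fixed $u$, we integrate by parts in $v$ in the direction $\nabla\widetilde U_N(u)$, on which $F_\tau$ does not depend. This replaces $\jb{\nabla\widetilde U_N,v}$ with $i\jb{f_\tau',\nabla\widetilde U_N}$. Letting $N\to\infty$, we obtain
\[
\E\big[F_\tau\mathsf e_\tau\vartheta(U)\big]\Big|_{\tau=0}^t=i\int_0^t\E\big[F_\tau\mathsf e_\tau\,(\vartheta'-\vartheta)(U)\,\jb{f_\tau',\nabla U}\big]\,d\tau .
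\]
Now let $\vartheta$ and $\vartheta'$ converge to the exponential function, with $|\vartheta(x)|+|\vartheta'(x)|\les e^x$. Since $e^U\rho$ is a multiple of $\rho_0$, dominated convergence gives
\[
\int F_t\,\mathsf e_t\,d\rho_0=\int F\,\mathsf e_0\,d\rho_0 .
\]
As $S_t$ preserves $\rho_0$ and $f_0,f_0'$ are arbitrary, $F_t=F\circ S_{-t}$ almost surely.

It follows that $F$ is invariant under the shifts by $S_t(0,\gamma)$, for all $t\in\R$ and $\gamma\in C_c^\infty(\{g>0\})$. These vectors span a dense subspace of $\HH$. Indeed, suppose that $\mathbf h\in\HH$ is orthogonal to all of them, and let $h$ be the solution of $(\Box_m+g)h=0$ with data $\mathbf h$. Then $\dt h=0$ on $\R\times\{g>0\}$. So $\dt h$ is a free solution which vanishes on an open cylinder, and it vanishes identically by the Holmgren--John uniqueness theorem. Hence $(m^2+g-\Delta)h=0$. This means that $\mathbf h$ is orthogonal to $C_c^\infty\times C_c^\infty$, and so $\mathbf h=0$.

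By the Gaussian zero-one law \cite[Section 2.5]{Bog}, a measurable function that is invariant under a dense subspace of the Cameron--Martin space is almost surely constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m>0$, and let $F\in L^2(\rho)$ be an eigenfunction of the flow. Since $|F|$ is invariant, $F\one_{\{|F|\le K\}}$ is a bounded eigenfunction for every $K$, and so are its time translates. They are non-radiating by Proposition \ref{flux}(i), and constant by Theorem \ref{rigid}. Thus every eigenfunction is constant, which is weak mixing.

Let $m=0$ and $t\ne0$. The Pinsker algebra of $\Phi_t$ is invariant under the whole flow. By Proposition \ref{flux}(ii) and Theorem \ref{rigid}, every bounded function measurable with respect to it is constant. An automorphism with trivial Pinsker algebra is a Kolmogorov automorphism, and is mixing of all orders \cite{Rok}. Mixing of all orders passes from $\Phi_1$ to the flow by strong continuity. This proves (ii), and also (i) for $m=0$.
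\end{proof}

\end{document}
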